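\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\def\inn{\operatorname{Inn}}
\def\mlt{\operatorname{Mlt}}
\def\Hom{\operatorname{Hom}}
\newcommand{\F}{\mathbb F}
\newcommand{\ncl}[1]{\langle #1\rangle^Q}

\title[Loops with commuting inner mappings]{The structure of loops with commuting inner mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that the loops with abelian inner mapping group are precisely certain
explicit modifications of loops of nilpotency class at most two. The
modifications are controlled by three alternating forms, in three, four and
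five variables. The last two forms yield counterexamples to the AIM conjecture.
A loop of order $n$ and nilpotency class three with commuting inner mappings
exists if and only if $n$ is divisible by $2^7$ or by $3^{15}$. We also give a
short, computer-free proof that the nilpotency class never exceeds three.
\end{abstract}

\maketitle

\section{Introduction}

For groups, having commuting inner automorphisms is the same as being nilpotent
of class at most two. For loops only one implication survives. Call a loop with
abelian inner mapping group an \emph{AIM loop}. Bruck \cite{BruckTAMS} showed
that loops of class at most two are AIM loops. Niemenmaa and Kepka \cite{NK}
proved that finite AIM loops are nilpotent, and Cs\"org\H{o} \cite{Csorgo} found
an AIM loop of order $128$ and class three. AIM loops that are not of class at
most two are now said to be of \emph{Cs\"org\H{o} type}.

Dr\'apal and Vojt\v{e}chovsk\'y \cite{DV1} obtained many loops of Cs\"org\H{o}
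type by modifying the multiplication in a group of class two according to a
trilinear alternating form. In \cite[Problem 7.1]{DV1} they asked whether a loop
of Cs\"org\H{o} type can (i) have class greater than three, (ii) have order less
than $128$, (iii) have odd order, (iv) be constructed by their modifications,
(v) be Moufang, (vi) have a multiplication group of order less than $8192$.
Nagy and Vojt\v{e}chovsk\'y \cite{NV} answered (v) in the affirmative. The
sequel \cite{DV2} shows that group modifications give no examples for (ii) or
(iii), but it leaves both questions open for general loops.

The known examples led Kinyon to the \emph{AIM conjecture}, published by Kinyon,
Veroff and Vojt\v{e}chovsk\'y in \cite{KVV}: \emph{if $Q$ is an AIM loop, then
$Q/N(Q)$ is an abelian group and $Q/Z(Q)$ is a group.} It became the subject of a
long project in automated deduction, and it is reported in \cite{KVV} to hold
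for Moufang, left Bol, automorphic and LC loops, among others. In 2023 the same
three authors announced that every AIM loop has class at most three
\cite{Kinyon}. This consequence of the conjecture, called the weak AIM
conjecture, answers (i). Their proof uses computer derivations. The full
conjecture was still listed as a conjecture in June 2025 \cite{Veroff}.

In this paper we describe all AIM loops and disprove the AIM conjecture. Our
main results are as follows.
\begin{enumerate}
\item[(a)] A loop is an AIM loop if and only if it arises from a loop of class
at most two by the explicit modification of Theorem \ref{Th:Main}. The
modification is controlled by three alternating forms, and we determine exactly
which triples of forms occur (Theorems \ref{Th:Forms} and \ref{Th:Realize}). No
finiteness is assumed.
\item[(b)] A loop of Cs\"org\H{o} type of order $n$ exists if and only if $2^7$
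or $3^{15}$ divides $n$. A commutative one exists if and only if $3^{16}$
divides $n$. The multiplication group of a loop of Cs\"org\H{o} type has at
least $8192$ elements (Theorem \ref{Th:Orders}).
\item[(c)] The two assertions of the AIM conjecture are equivalent for each AIM
loop (Corollary \ref{Cr:Conjecture}). A counterexample of order $n$ exists if
and only if $2^{15}$ or $3^{15}$ divides $n$ (Theorem \ref{Th:Orders}).
\end{enumerate}
Thus the answer to (iii) is yes, and the answers to (ii) and (vi) are no. As for
(iv), every loop $Q$ constructed by the modifications of \cite{DV1} has $Q/Z(Q)$
associative \cite[Lemma 4.2]{DV1}, so modifications of groups do not give all
AIM loops. By (a), modifications of loops of class two do.

In Section \ref{Sc:Abelian} we attach an abelian normal subgroup of the
multiplication group to each element of an AIM loop. In Section \ref{Sc:Class}
we use these subgroups to show that iterated commutators and associators are
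alternating, and that the class is at most three. This bound is due to Kinyon,
Veroff and Vojt\v{e}chovsk\'y. We prove it by hand so that nothing here depends
on a computer. We have not compared our argument with their derivations, in
which some of our identities may well occur. The three forms are studied in
Section \ref{Sc:Forms}. Section \ref{Sc:Modifications} contains the general
construction, which extends the idea of modification from \cite{DV1}. Examples
are given in Section \ref{Sc:Explicit}, orders are determined in Section
\ref{Sc:Orders}, and some open problems close the paper.

A reader who only wants to check that the AIM conjecture fails needs just Lemma
\ref{Lm:Mu}, formula \eqref{Eq:Minor} and Subsection \ref{Ss:Commutative}.

\subsection{Background on loops}

The facts recalled here are standard; see \cite{BruckTAMS}, \cite{Bruck}.
Mappings are composed from right to left. For a loop $Q$, the translations
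$L_x:y\mapsto xy$ and $R_x:y\mapsto yx$ generate the \emph{multiplication group}
$\mlt Q$. The stabilizer of $1$ is the \emph{inner mapping group} $\inn Q$. It
is generated by the \emph{standard generators}
\begin{displaymath}
    T(x)=L_x^{-1}R_x,\quad L(x,y)=L_y^{-1}L_x^{-1}L_{xy},\quad
    R(x,y)=R_{xy}^{-1}R_yR_x.
\end{displaymath}
Commutators and associators are given by $xy=(yx)[x,y]$ and
$xy\cdot z=(x\cdot yz)[x,y,z]$. The \emph{nucleus} $N(Q)$ is the set of all $x$
with $[x,y,z]=[y,x,z]=[y,z,x]=1$ for all $y$, $z$. The \emph{center} $Z(Q)$
consists of the elements of $N(Q)$ that commute with all elements of $Q$; it is
also the set of common fixed points of $\inn Q$. If $c\in Z(Q)$ then $L_c=R_c$
is central in $\mlt Q$. Standard generators, commutators and associators do not
change when an argument is multiplied by a central element, and they are trivial
when an argument is central.

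The partitions of $Q$ invariant under $\mlt Q$ are exactly the partitions into
cosets of normal subloops. For $N\unlhd Q$, the action on cosets is an
epimorphism $\mlt Q\to\mlt(Q/N)$ that maps $\inn Q$ onto $\inn(Q/N)$. We denote
its kernel by $M(N)$. The smallest normal subloop containing $x$ is denoted by
$\ncl{x}$, and $Q'$ is the smallest normal subloop for which $Q/Q'$ is an abelian
group. The trivial loop has \emph{(nilpotency) class} zero, and $Q$ has class at
most $n+1$ if $Q/Z(Q)$ has class at most $n$.

A mapping of several variables is \emph{alternating} if it changes sign under
every transposition of its arguments and vanishes when two arguments coincide.
Additivity is not part of this definition.

\section{Abelian normal subgroups of the multiplication group}\label{Sc:Abelian}

In Sections \ref{Sc:Abelian}--\ref{Sc:Forms}, let $Q$ be an AIM loop,
$G=\mlt Q$ and $H=\inn Q$. The stabilizer $G_x$ of $x\in Q$ is conjugate to $H$,
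hence abelian.

For $x\in Q$, let $N_x$ be the smallest normal subloop modulo which $x$ is
central, and let $M_x=M(N_x)$. Then $N_x\le\ncl{x}$, and all elements of
$\ncl{x}$ are central modulo $N_x$. A commutator or associator with $x$ among
its arguments lies in $N_x$. A standard generator with $x$ among its arguments
lies in $M_x$, and so does $L_w$ for every $w\in N_x$.

\begin{lemma}\label{Lm:TwoPoints}
$H\cap G_x$ centralizes $M_x$.
\end{lemma}
\begin{proof}
The group $P=\langle H,G_x\rangle$ contains $G_x$, so the orbit $P(x)$ is a
block of $G$ whose setwise stabilizer is $P$. Thus $P(x)=xN$ for some
$N\unlhd Q$, and $M(N)\le P$. As $H$ stabilizes $xN$, the element $x$ is central
modulo $N$. Hence $N_x\le N$ and $M_x\le P$. Finally, $H\cap G_x$ is central in
$P$ because $H$ and $G_x$ are abelian.
\end{proof}

\begin{proposition}\label{Pr:Abelian}
The group $M_x$ is abelian for every $x\in Q$.
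\end{proposition}
\begin{proof}
The center $C$ of $M_x$ is normal in $G$. Its orbits are therefore the cosets of
some $N\unlhd Q$, and $C\le M(N)$. For $y\in Q$, the permutations
\begin{displaymath}
    L_{yx}^{-1}R_xL_y\quad\text{and}\quad R_{xy}^{-1}L_xR_y
\end{displaymath}
fix both $1$ and $x$. They lie in $M_x$, since $x$ is central modulo $N_x$. By
Lemma \ref{Lm:TwoPoints} they lie in $C$. Consequently,
\begin{displaymath}
    yx\cdot z=yz\cdot x\quad\text{and}\quad z\cdot xy=x\cdot zy
\end{displaymath}
hold modulo $N$ for all $y$, $z$. Taking $y=1$ gives $xz=zx$ modulo $N$. Then,
still modulo $N$,
\begin{gather*}
    xy\cdot z=yx\cdot z=yz\cdot x=x\cdot yz,\qquad
    yx\cdot z=x\cdot yz=y\cdot xz,\\
    zy\cdot x=x\cdot zy=z\cdot xy=z\cdot yx.
\end{gather*}
So $x$ is central modulo $N$, and $N_x\le N$. It follows that $C$ is transitive
on every orbit of $M_x$. Given $m\in M_x$ and $y\in Q$, choose $c\in C$ with
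$c(y)=m(y)$. Since $m$ commutes with $C$, it agrees with $c$ on the whole orbit
of $y$. Hence $M_x$ induces an abelian group on each of its orbits, and so it is
abelian.
\end{proof}

\begin{corollary}\label{Cr:Module}
\begin{enumerate}
\item[(i)] The mapping $M_x\to N_x$, $m\mapsto m(1)$ is an epimorphism, $N_x$ is
an abelian group, and $H$ acts on $N_x$ by automorphisms.
\item[(ii)] Every element of $H\cap M_{x_1}\cdots M_{x_n}$ fixes
$N_{x_1}\cap\dots\cap N_{x_n}$ pointwise.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Let $m$, $m'\in M_x$ and $w=m(1)$. Then $L_w\in M_x$, so
$mm'(1)=m'(w)=m'L_w(1)=L_wm'(1)=m(1)\cdot m'(1)$. The mapping is onto because
$L_w(1)=w$ for $w\in N_x$. For $h\in H$ we have $h(m(1))=hmh^{-1}(1)$, which
gives the last claim.

(ii) If $w$ lies in every $N_{x_i}$ then $L_w$ lies in every $M_{x_i}$. Thus an
element $h$ of $H\cap M_{x_1}\cdots M_{x_n}$ commutes with $L_w$, and
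$h(w)=L_wh(1)=w$.
\end{proof}

We will write the groups $N_x$ and $Z(Q)$ additively when convenient, and regard
them as modules over the group ring $\mathbb ZH$. These structures agree on
intersections, because the addition is always the loop operation. For $h\in H$,
define $d_h:Q\to Q$ by
\begin{displaymath}
    h(z)=z\cdot d_h(z).
\end{displaymath}
Then $d_h(z)\in N_z$, and $d_h(w)=(h-1)w$ whenever $w$ lies in some $N_x$.

\begin{lemma}\label{Lm:Differences}
For all $h$, $k\in H$ and $x$, $y$, $z\in Q$ we have
\begin{gather}
    d_{hk}(z)=d_h(z)+h\,d_k(z),\qquad d_hd_k=d_kd_h,\label{Eq:Commute}\\
    d_{T(x)}(z)=[z,x],\quad d_{L(x,y)}(z)=[x,y,z],\quad
    d_{R(x,y)}(z)=[z,x,y].\label{Eq:Brackets}
\end{gather}
\end{lemma}
\begin{proof}
The elements $m_h=L_z^{-1}hL_zh^{-1}$ lie in $M_z$ and satisfy $m_h(1)=d_h(z)$
and $m_{hk}=m_h\cdot hm_kh^{-1}$. Corollary \ref{Cr:Module}(i) yields the first
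formula. As $hk=kh$, we get $(h-1)d_k(z)=(k-1)d_h(z)$, which is the second.

For \eqref{Eq:Brackets} we use Corollary \ref{Cr:Module}(ii) three times. The
inner mapping $(L_xL_z)^{-1}L_{xz}$ lies in $M_x$, so it fixes $[z,x]$. Thus
$zx=L_{xz}[z,x]=x\cdot z[z,x]$. The inner mapping
$(L_xL_yL_z)^{-1}L_{x\cdot yz}=L(y,z)L(x,yz)$ lies in $M_yM_x$, so it fixes
$[x,y,z]$. Thus $xy\cdot z=x(y\cdot z[x,y,z])$. The inner mapping
$(R_{xy}L_z)^{-1}L_{z\cdot xy}$ is congruent to $T(xy)^{-1}$ modulo $M_z$, and
$T(xy)$ is congruent to $T(y)\in M_y$ modulo $M_x$. It therefore lies in
$M_xM_yM_z$ and fixes $[z,x,y]$. Thus $zx\cdot y=z[z,x,y]\cdot xy$.
\end{proof}

\section{The nilpotency class}\label{Sc:Class}

\subsection{Polarization}

Call a mapping $B:Q\to G$ \emph{tame} if, for all $x$, $y$, $y'\in Q$,
\begin{displaymath}
    y\equiv y'\bmod\ncl{x}\quad\text{implies}\quad B(y)\equiv B(y')\bmod M_x.
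\end{displaymath}
Call $w:Q\to Q$ \emph{tame} if the same hypothesis implies
$w(y)\equiv w(y')\bmod N_x$. In that case $y\mapsto L_{w(y)}$ is tame. Since
$\ncl{x}$ is central modulo $N_x$, standard generators, commutators and
associators are tame as functions of any one of their arguments. Constant
mappings are tame. If $B$ is tame and $g\in G$, then $y\mapsto gB(y)$ and
$y\mapsto B(g(y))$ are tame.

\begin{lemma}\label{Lm:Polarization}
Let $w:Q\to Q$ be tame with $w(1)=1$. Let $\beta:Q\to\mathbb ZH$ be an integral
linear combination of tame mappings $Q\to H$, with $\beta(1)=0$. Then, for all
$x$, $y\in Q$, we have $w(x)\in N_x$, $\beta(y)w(x)\in N_x\cap N_y$, and
\begin{displaymath}
    \beta(x)w(x)=0,\qquad \beta(y)w(x)=-\beta(x)w(y).
\end{displaymath}
\end{lemma}
\begin{proof}
If $\beta=\sum n_iB_i$ then
$\beta(y)=\sum n_iB_i(1)\bigl(B_i(1)^{-1}B_i(y)-1\bigr)$. We can therefore
assume that $\beta(y)=B(y)-1$, where $B:Q\to H$ is tame and $B(1)=1$. Put
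$A(x)=L_{w(x)}$. Tameness gives $w(x)\in N_x$ and $A(x)$, $B(x)\in M_x$. Hence
$\beta(x)w(x)=0$ by Corollary \ref{Cr:Module}(ii).

Write $(g,g')=gg'g^{-1}g'^{-1}$ for $g$, $g'\in G$. Then $(B(y),A(x))$ lies in
$M_x\cap M_y$, and it maps $1$ to $\beta(y)w(x)$ by Corollary
\ref{Cr:Module}(i). In particular, $\beta(y)w(x)\in N_x\cap N_y$.

By Proposition \ref{Pr:Abelian}, the subgroup $M_x\cap M_y$ is central in
$M_xM_y$ and the quotient is abelian. So $(-,-)$ is bimultiplicative on
$M_xM_y$. By tameness, $A(xy)$ is congruent to $A(y)$ modulo $M_x$ and to $A(x)$
modulo $M_y$. Hence $A(xy)\equiv A(x)A(y)$ modulo $M_x\cap M_y$, and likewise
for $B$. As $M_{xy}$ is abelian,
\begin{displaymath}
    1=(B(xy),A(xy))=(B(x)B(y),A(x)A(y))=(B(x),A(y))\,(B(y),A(x)).
\end{displaymath}
Evaluating at $1$ finishes the proof.
\end{proof}

The three forms of $Q$ are defined by
\begin{gather*}
    f_3(x,y,z)=[[x,y],z],\qquad f_4(x,y,z,u)=[[x,y,z],u],\\
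    f_5(x,y,z,u,v)=[[x,y,z],u,v].
\end{gather*}

\begin{lemma}\label{Lm:Alternating}
The mappings $f_3$, $f_4$, $f_5$ are alternating, $2f_3=0$, and
\begin{equation}\label{Eq:OtherBrackets}
\begin{gathered}
    {}[[x,y],z,u]=[z,u,[x,y]]=f_4(x,y,z,u),\\
    {}[u,v,[x,y,z]]=f_5(x,y,z,u,v).
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{Eq:Brackets}, the three forms are equal to $(T(z)-1)[x,y]$,
$(T(u)-1)[x,y,z]$ and $(R(u,v)-1)[x,y,z]$. By Lemma \ref{Lm:Polarization}, each
changes sign when an argument of the inner bracket is exchanged with one of the
remaining arguments, and vanishes when two such arguments coincide. These
transpositions generate the symmetric group, so the forms are alternating.

The rest follows from $d_hd_k=d_kd_h$. Indeed,
$f_3(x,y,z)=d_{T(z)}d_{T(y)}(x)$ is symmetric in $y$ and $z$, so $2f_3=0$.
Furthermore,
\begin{align*}
    [[x,y],z,u]&=d_{T(y)}d_{R(z,u)}(x)=f_4(x,z,u,y),\\
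    [z,u,[x,y]]&=d_{T(y)}d_{L(z,u)}(x)=f_4(z,u,x,y),\\
    [u,v,[x,y,z]]&=d_{R(y,z)}d_{L(u,v)}(x)=f_5(u,v,x,y,z),
\end{align*}
and the three permutations of the arguments are even.
\end{proof}

\subsection{Commutators and associators as arguments}

Let $B:Q\to H$ and $w:Q\to Q$ be tame, with $B(1)=1$ and $w(1)=1$. Define the
following elements of $N_x$:
\begin{align*}
    \Phi(x,y)&=(B(y)-1)w(x),\\
    \Phi_2(x,y,z)&=\Phi(x,yz)-\Phi(x,y)-\Phi(x,z),\\
    \Phi_3(x,y,z,u)&=\Phi_2(x,y,zu)-\Phi_2(x,y,z)-\Phi_2(x,y,u).
\end{align*}
Each $f_n$, as a function of its first and last arguments with the others fixed,
is a mapping $\Phi$ of this kind.

\begin{lemma}\label{Lm:Defects}
The mappings $\Phi_2$ and $\Phi_3$ are alternating, and
\begin{displaymath}
    \Phi(x,[y,z])=2\Phi_2(x,y,z),\qquad \Phi(x,[y,z,u])=-2\Phi_3(x,y,z,u).
\end{displaymath}
\end{lemma}
\begin{proof}
We have $\Phi_2(x,y,z)=\beta_2(y,z)w(x)$ and
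$\Phi_3(x,y,z,u)=\beta_3(y,z,u)w(x)$, where
\begin{align*}
    \beta_2(y,z)&=B(yz)-B(y)-B(z)+1,\\
    \beta_3(y,z,u)&=\beta_2(y,zu)-\beta_2(y,z)-\beta_2(y,u).
\end{align*}
As functions of any one argument, $\beta_2$ and $\beta_3$ satisfy the hypothesis
of Lemma \ref{Lm:Polarization}. Hence $\Phi_2$ and $\Phi_3$ are alternating.

Let $p$ be a product of $y_1,\dots,y_n$, in any order and bracketing, and let
$q\in N_{y_1}\cap\dots\cap N_{y_n}$. We claim that
\begin{equation}\label{Eq:Split}
    \Phi(x,pq)=\Phi(x,p)+\Phi(x,q).
\end{equation}
The difference of the two sides is $\Phi_2(x,p,q)=-\beta_2(p,x)w(q)$. The
element $w(q)\in N_q\le\ncl{q}$ lies in every $N_{y_i}$. Replacing the $y_i$ by
$1$ one at a time, we see from tameness that $B(px)\equiv B(x)$ and
$B(p)\equiv1$ modulo $M_{y_1}\cdots M_{y_n}$. So $\beta_2(p,x)w(q)=0$ by
Corollary \ref{Cr:Module}(ii), and \eqref{Eq:Split} holds.

Now \eqref{Eq:Split} gives
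\begin{displaymath}
    \Phi(x,[y,z])=\Phi(x,yz)-\Phi(x,zy)=\Phi_2(x,y,z)-\Phi_2(x,z,y)
    =2\Phi_2(x,y,z)
\end{displaymath}
and
\begin{align*}
    \Phi(x,[y,z,u])&=\Phi(x,yz\cdot u)-\Phi(x,y\cdot zu)\\
    &=\Phi_2(x,yz,u)+\Phi_2(x,y,z)-\Phi_2(x,y,zu)-\Phi_2(x,z,u)\\
    &=-\Phi_3(x,u,y,z)-\Phi_3(x,y,z,u)=-2\Phi_3(x,y,z,u).\qedhere
\end{align*}
\end{proof}

\begin{theorem}[announced in \cite{Kinyon}]\label{Th:Class}
Every AIM loop is nilpotent of class at most three.
\end{theorem}
\begin{proof}
For $0\le j\le3$, let $(P_j)$ be the statement that $d_ld_kd_h(z)=1$ for all
$z\in Q$ whenever $h$, $k$, $l$ are standard generators, exactly $j$ of which
are of type $L$ or $R$. By \eqref{Eq:Commute}, the order of $h$, $k$, $l$ does
not matter.

Let $j\le2$. If exactly $j$ of the generators $k$, $l$ are of type $L$ or $R$,
then by Lemma \ref{Lm:Alternating} the element $d_ld_k(q)$ is, up to sign, the
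value of $f_{3+j}$ at $q$ and the arguments of $k$ and $l$. Therefore $(P_j)$
says that $f_{3+j}$ vanishes whenever its last argument is a commutator, and
$(P_{j+1})$ says that it vanishes whenever its last argument is an associator.

Apply Lemma \ref{Lm:Defects} to the mappings $\Phi$ that come from $f_{3+j}$.
For $j=0$ we have $2\Phi=0$, hence $2\Phi_2=0$, and $(P_0)$ holds. If $(P_j)$
holds for some $j\le2$, then $2\Phi_2=0$, hence $2\Phi_3=0$, and $(P_{j+1})$
holds. So all four statements are true.

Thus $d_kd_h(z)\in Z(Q)$ for all standard generators $h$, $k$. Then every
$d_h(z)$ is central in $\overline Q=Q/Z(Q)$, so $\overline Q/Z(\overline Q)$ has
trivial inner mapping group and is an abelian group.
\end{proof}

\section{Three alternating forms}\label{Sc:Forms}

By Theorem \ref{Th:Class}, the values of $f_3$, $f_4$, $f_5$ generate a subgroup
$Z$ of $Z(Q)\cap Q'$. By Lemma \ref{Lm:Alternating}, commutators and associators
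are central modulo $Z$. So $Q/Z$ has class at most two, and $Q$ is of
Cs\"org\H{o} type if and only if $Z\ne1$. Put
\begin{equation}\label{Eq:VW}
    V=Q/Q',\qquad W=Q'/Z.
\end{equation}
Then $W$ is the subgroup of $Z(Q/Z)$ generated by the commutators and
associators of $Q/Z$.

If the first argument of $f_n$ is multiplied by an element of $Q'$, the inner
bracket changes by an element of $Z$, so the value of $f_n$ does not change.
Being alternating, the forms can thus be viewed as mappings $f_n:V^n\to Z$.

\begin{lemma}\label{Lm:Hom}
The group $H\cap M(Z)$ fixes $Q'$ pointwise. For every $h\in H$, the mapping
$d_h$ induces a homomorphism $W\to Z$.
\end{lemma}
\begin{proof}
Let $k\in H\cap M(Z)$ and $y\in Q$. Then $L_c^{-1}k\in G_y$ for some $c\in Z$.
As $L_c$ is central and $G_y$ is abelian, $k$ centralizes $G_y$. So $k$
centralizes the normal subgroup $K=\langle G_y;\;y\in Q\rangle$, and it
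therefore fixes the orbit $N=K(1)$ pointwise. This orbit is a normal subloop with
$H\le K\le M(N)$. Hence $Q/N$ is an abelian group and $Q'\le N$.

Let $h\in H$ and $w$, $w'\in Q'$. Since $w$ is central modulo $Z$, we have
$d_h(w)\in Z$ and $k=L_{h(w)}^{-1}hL_wh^{-1}\in H\cap M(Z)$. By the first part,
$h(ww')=L_{h(w)}kh(w')=h(w)h(w')$. Thus $d_h:Q'\to Z$ is a homomorphism, and it
is trivial on $Z$.
\end{proof}

Let $V$ and $Z$ be any abelian groups. We call a triple of alternating mappings
$f_n:V^n\to Z$, $n=3,4,5$, \emph{admissible} if $f_4$ and $f_5$ are additive in
each argument, $2f_3=0$, $3f_5=0$, and
\begin{equation}\label{Eq:Admissible}
    f_3(x+y,z,u)-f_3(x,z,u)-f_3(y,z,u)=3f_4(x,y,z,u).
\end{equation}
These conditions imply $6f_4=0$.

\begin{theorem}\label{Th:Forms}
The triple $(f_3,f_4,f_5)$ of an AIM loop is admissible.
\end{theorem}
\begin{proof}
In a loop of class at most two, with the center written additively, we have
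\begin{gather}
    [xy,z,u]+[x,y,zu]=[x,y,z]+[x,yz,u]+[y,z,u],\label{Eq:Pentagon}\\
    [xy,z]-[x,z]-[y,z]=[x,y,z]-[x,z,y]+[z,x,y].\label{Eq:Hexagon}
\end{gather}
The first identity compares the two ways of rebracketing $(xy\cdot z)u$ to
$x(y\cdot zu)$. The second is obtained by passing from $xy\cdot z$ through
$x\cdot yz$, $x\cdot zy$, $xz\cdot y$ and $zx\cdot y$ to $z\cdot xy$. Both hold
in $Q/Z$, and by Lemma \ref{Lm:Hom} we may apply any $d_h$ to them.

Let $g(x,y,z)$ be obtained from $f_4$ or $f_5$ by fixing the arguments after the
third, and let
\begin{displaymath}
    \Delta(x,y,z,u)=g(x+y,z,u)-g(x,z,u)-g(y,z,u)
\end{displaymath}
for $x$, $y$, $z$, $u\in V$. For fixed $u$ we have
$\Delta(x,y,z,u)=\pm\Phi_2(z,x,y)$ for a suitable $\Phi$, so $\Delta$ is
alternating in $x$, $y$, $z$ by Lemma \ref{Lm:Defects}. It is also symmetric in
$x$, $y$ and alternating in $z$, $u$. Hence $2\Delta=0$, and $\Delta$ is
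symmetric in all four arguments. Since $g(x,y,z)=d_h([x,y,z])$ for a fixed $h$,
identity \eqref{Eq:Pentagon} holds for $g$. As $g$ is alternating, it can be
rewritten as
\begin{displaymath}
    \Delta(x,y,z,u)+\Delta(z,u,x,y)+\Delta(y,z,x,u)=0.
\end{displaymath}
So $3\Delta=0$, and therefore $\Delta=0$. Thus $f_4$ and $f_5$ are additive in
each argument.

Applying $d_{T(u)}$ to \eqref{Eq:Hexagon} gives \eqref{Eq:Admissible}. Applying
$d_{R(u,v)}$ to it and using \eqref{Eq:OtherBrackets} gives
\begin{displaymath}
    3f_5(x,y,z,u,v)=f_4(x+y,z,u,v)-f_4(x,z,u,v)-f_4(y,z,u,v)=0.\qedhere
\end{displaymath}
\end{proof}

\begin{corollary}
Every AIM loop $Q$ has a central subgroup $Z$ of exponent dividing six such that
$Q/Z$ has class at most two. In particular, if $Z(Q)$ has no elements of order
two or three, then $Q$ has class at most two.
\end{corollary}

\begin{corollary}\label{Cr:Conjecture}
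The following conditions are equivalent for an AIM loop $Q$:
\begin{enumerate}
\item[(i)] $Q/Z(Q)$ is a group,
\item[(ii)] $Q'\le N(Q)$, that is, $N(Q)\unlhd Q$ and $Q/N(Q)$ is an abelian
group,
\item[(iii)] $f_4=0$ and $f_5=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
By \eqref{Eq:Brackets} and \eqref{Eq:OtherBrackets}, condition (iii) says that
all standard generators fix all associators, which is (i). Also, (ii) implies
(iii) by \eqref{Eq:OtherBrackets} and the definition of $f_5$.

Assume (i) and (iii). By \eqref{Eq:OtherBrackets}, $d_{L(x,y)}$ and $d_{R(x,y)}$
are trivial on commutators and associators. Let $k=(L_xR_y)^{-1}R_yL_x\in H$.
As associators are central, $d_k(z)=[x,z,y]\in Z(Q)$. So $d_kd_h=d_hd_k$ is
trivial for every $h\in H$, and $d_k$ is trivial on commutators and associators,
too. By Lemma \ref{Lm:Hom}, all three mappings are trivial on $Q'$, which is
(ii).
\end{proof}

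\section{Modifications of loops of nilpotency class two}\label{Sc:Modifications}

\subsection{The construction}

By a \emph{cocycle} we mean any mapping of two variables from a loop to an
abelian group that vanishes when one of the arguments is the neutral element.
Let $V$, $W$, $Z$ be abelian groups, and let $\theta:V\times V\to W$ be a
cocycle. Let $S$ be the loop on $V\times W$ with
\begin{displaymath}
    (x,u)(y,v)=(x+y,\,u+v+\theta(x,y)).
\end{displaymath}
The subgroup $W=0\times W$ is central in $S$, and the commutators and
associators of $S$ are
\begin{align*}
    c(x,y)&=\theta(x,y)-\theta(y,x),\\
    a(x,y,z)&=\theta(x,y)+\theta(x+y,z)-\theta(y,z)-\theta(x,y+z).
\end{align*}
For a cocycle $\varphi:S\times S\to Z$, let $S[\varphi]$ be the loop on
$S\times Z$ with
\begin{displaymath}
    (s,m)(s',n)=(ss',\,m+n+\varphi(s,s')).
\end{displaymath}
We call $\varphi$ \emph{flat} if $0\times W\times Z$ is central in $S[\varphi]$.
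In that case $S[\varphi]$ has class at most two. The zero cocycle is flat.

A \emph{setup} consists of $V$, $W$, $Z$, $\theta$, an admissible triple
$f_n:V^n\to Z$, and homomorphisms $t_x$, $r_{x,y}:W\to Z$ for $x$, $y\in V$,
such that
\begin{equation}\label{Eq:S1}
\begin{aligned}
    t_z\,c(x,y)&=f_3(x,y,z), & t_{x'}\,a(x,y,z)&=f_4(x,y,z,x'),\\
    r_{x',y'}\,c(x,y)&=f_4(x,y,x',y'),\quad &
    r_{x',y'}\,a(x,y,z)&=f_5(x,y,z,x',y'),
\end{aligned}
\end{equation}
and
\begin{equation}\label{Eq:S2}
    r\text{ is biadditive and alternating},\qquad t_{x+y}=t_x+t_y+3r_{x,y}.
\end{equation}
If the values of $c$ and $a$ generate $W$, then \eqref{Eq:S2} follows from
\eqref{Eq:S1} and admissibility, by evaluation on these generators. With a setup
we associate the cocycle $\mu:S\times S\to Z$ given by
\begin{equation}\label{Eq:Mu}
    \mu((x,u),(y,v))=t_y(u)+r_{x,y}(4u-v).
\end{equation}

\begin{lemma}\label{Lm:Mu}
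For every setup, $S[\mu]$ is an AIM loop. If $X$, $Y\in S[\mu]$ have first
coordinates $x$, $y$, then
\begin{equation}\label{Eq:Action}
\begin{gathered}
    T(X)(0,w,m)=(0,w,m+t_xw),\\
    L(X,Y)(0,w,m)=R(X,Y)(0,w,m)=(0,w,m+r_{x,y}w).
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Consider the permutations of $V\times W\times Z$ of the form
\begin{displaymath}
    g:(z,w,m)\mapsto(z+x,\;w+\alpha(z),\;m+\beta(z)w+\gamma(z)),
\end{displaymath}
with $x\in V$ and arbitrary mappings $\alpha:V\to W$, $\beta:V\to\Hom(W,Z)$,
$\gamma:V\to Z$. They form a group. If $g'$ has the data $x'$, $\alpha'$,
$\beta'$, $\gamma'$, then $g'g$ has the data $x+x'$ and
\begin{gather*}
    \alpha(z)+\alpha'(z+x),\qquad \beta(z)+\beta'(z+x),\\
    \gamma(z)+\gamma'(z+x)+\beta'(z+x)\alpha(z).
\end{gather*}
In particular, when $x=x'=0$, the permutations $g$ and $g'$ commute if and only
if
\begin{equation}\label{Eq:Criterion}
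    \beta'(z)\alpha(z)=\beta(z)\alpha'(z)\quad\text{for all }z\in V.
\end{equation}

Let $X=(x,u,n)$. The translation $L_X$ is of the above form with
$\alpha(z)=u+\theta(x,z)$ and $\beta(z)=-r_{x,z}$. So is $R_X$, with
$\alpha(z)=u+\theta(z,x)$ and $\beta(z)=t_x+4r_{z,x}$. The standard generators
fix the first coordinate. From $L_XT(X)=R_X$, $L_XL_YL(X,Y)=L_{XY}$,
$R_{XY}R(X,Y)=R_YR_X$ and \eqref{Eq:S2} we obtain their data:
\begin{displaymath}
\begin{array}{c|c|l}
    &\alpha(z)&\beta(z)\\
    \hline
    T(X)&c(z,x)&t_x+4r_{z,x}+r_{x,z}=t_x+3r_{z,x}\\
    L(X,Y)&a(x,y,z)&r_{y,z}+r_{x,y+z}-r_{x+y,z}=r_{x,y}\\
    R(X,Y)&a(z,x,y)&t_x+t_y-t_{x+y}+4(r_{z,x}+r_{z+x,y}-r_{z,x+y})=r_{x,y}
\end{array}
\end{displaymath}
Inner mappings fix $(0,0,0)$, so they have $\alpha(0)=0$ and $\gamma(0)=0$. This
gives \eqref{Eq:Action}.

It remains to check \eqref{Eq:Criterion} for pairs of standard generators. By
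\eqref{Eq:S1} and alternation, $r_{z,x'}$ annihilates every $\alpha(z)$ in the
table, and the homomorphisms $t_{x'}$, $r_{x',y'}$ do not distinguish $a(x,y,z)$
from $a(z,x,y)$. So \eqref{Eq:Criterion} reduces to
\begin{gather*}
    f_3(z,x,x')=f_3(z,x',x),\qquad f_4(x,y,z,x')=f_4(z,x',x,y),\\
    f_5(x,y,z,x',y')=f_5(x',y',z,x,y).
\end{gather*}
The first equality holds because $2f_3=0$. The other two involve even
permutations of the arguments.
\end{proof}

The loop $S[\varphi+\mu]$ is obtained from $S[\varphi]$ by multiplying each
product by a central element prescribed by $\mu$. Here is our main result.

\begin{theorem}\label{Th:Main}
A loop is an AIM loop if and only if it is isomorphic to $S[\varphi+\mu]$, where
$S$ and $\mu$ come from a setup and $\varphi$ is flat. The three forms of
$S[\varphi+\mu]$ are the forms of the setup, evaluated at the first coordinates.
\end{theorem}
\begin{proof}
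Let $\psi:S\times S\to Z$ be any cocycle. A standard generator $h$ of $S[\psi]$
depends only on the $S$-coordinates of its arguments, and it has the form
\begin{displaymath}
    (s,m)\mapsto(\bar h(s),\,m+\varepsilon_h^\psi(s)).
\end{displaymath}
Here $\bar h$ is the corresponding standard generator of $S$, and
$\varepsilon_h^\psi(s)$ is a signed sum of values of $\psi$ at points that do
not depend on $\psi$. So $\varepsilon_h^\psi$ is additive in $\psi$. The cocycle
$\psi$ is flat if and only if every $\varepsilon_h^\psi$ vanishes on $W$. Since
$S$ is an AIM loop by Bruck's theorem, $S[\psi]$ is an AIM loop if and only if
\begin{displaymath}
    \varepsilon_h^\psi(s)+\varepsilon_k^\psi(\bar h(s))
    =\varepsilon_k^\psi(s)+\varepsilon_h^\psi(\bar k(s))
\end{displaymath}
for all $h$, $k$, $s$. The cocycles with this property form a group under
addition.

Suppose that $\mu$ comes from a setup and $\varphi$ is flat. Then $S[\varphi]$
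is an AIM loop by Bruck's theorem, and $S[\mu]$ is one by Lemma \ref{Lm:Mu}.
Hence so is $S[\varphi+\mu]$. As $\varphi$ is flat, \eqref{Eq:Action} remains
valid in $S[\varphi+\mu]$. The commutators and associators of this loop have the
form $(0,c(x,y),m)$ and $(0,a(x,y,z),m)$. So \eqref{Eq:Brackets},
\eqref{Eq:Action} and \eqref{Eq:S1} show that its forms are those of the setup.

Conversely, let $Q$ be an AIM loop, with $V$, $W$, $Z$ and $f_n$ as in Section
\ref{Sc:Forms}. The triple is admissible by Theorem \ref{Th:Forms}. As $W$ is
central in $Q/Z$ and $Z$ is central in $Q$, a choice of coset representatives
identifies $Q/Z$ with $S$ and $Q$ with $S[\psi]$, for suitable cocycles $\theta$
and $\psi$. For $x$, $y\in Q$, let $t_x$ and $r_{x,y}$ be the homomorphisms
$W\to Z$ induced by $d_{T(x)}$ and $d_{R(x,y)}$, according to Lemma
\ref{Lm:Hom}. Then \eqref{Eq:S1} holds by Lemma \ref{Lm:Alternating}. The values
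of $c$ and $a$ generate $W$. It follows that $t_x$ and $r_{x,y}$ depend only on
the classes of $x$ and $y$ in $V$, that \eqref{Eq:S2} holds, and, by
\eqref{Eq:OtherBrackets}, that $d_{L(x,y)}$ also induces $r_{x,y}$.

We thus have a setup, and \eqref{Eq:Action} holds both in $S[\psi]$ and in
$S[\mu]$. So $\varepsilon_h^\psi$ and $\varepsilon_h^\mu$ agree on $W$ for every
$h$, and $\varphi=\psi-\mu$ is flat.
\end{proof}

\subsection{Constructing a setup from the forms}

We need cocycles whose associator is a determinant. These are classical: they
occur in code loops \cite{Griess} and in commutative Moufang loops of order $81$
\cite{Bruck}; see also \cite{Hsu}. For vectors $x$, $y$ over $\F_p$ and indices
$i<j<k$, put
\begin{displaymath}
    \theta_{ijk}(x,y)=
    \begin{cases}
        x_ix_jy_k+x_ix_ky_j+x_jx_ky_i&\text{if }p=2,\\
        (x_i-y_i)(x_jy_k-x_ky_j)&\text{if }p=3.
    \end{cases}
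\end{displaymath}
Then
\begin{equation}\label{Eq:Minor}
    \theta_{ijk}(x,y)+\theta_{ijk}(x+y,z)-\theta_{ijk}(y,z)-\theta_{ijk}(x,y+z)
    =\begin{vmatrix}x_i&x_j&x_k\\ y_i&y_j&y_k\\ z_i&z_j&z_k\end{vmatrix}.
\end{equation}
Indeed, for $p=2$ the left-hand side expands to the permanent of the matrix. For
$p=3$ it expands to $x_i\omega(y,z)+2y_i\omega(x,z)+z_i\omega(x,y)$, where
$\omega(x,y)=x_jy_k-x_ky_j$.

\begin{theorem}\label{Th:Realize}
Every admissible triple $f_n:V^n\to Z$ belongs to a setup, and hence occurs in
an AIM loop. If $V=\F_p^d$ and $Z=\F_p$ with $p\in\{2,3\}$, then $W$ can be
taken to be a vector space over $\F_p$ of dimension at most
$\binom d2+\binom d3$.
\end{theorem}
\begin{proof}
Let $W$ be the subgroup of $Z^V\times Z^{V\times V}$ generated by the pairs of
functions
\begin{align*}
    \tilde c(x,y)&=\bigl(f_3(x,y,-),\;f_4(x,y,-,-)\bigr),\\
    \tilde a(x,y,z)&=\bigl(f_4(x,y,z,-),\;f_5(x,y,z,-,-)\bigr).
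\end{align*}
Let $t_x$ evaluate the first component at $x$, and let $r_{x,y}$ evaluate the
second at $(x,y)$. It suffices to find $\theta$ with $c=\tilde c$ and
$a=\tilde a$, since \eqref{Eq:S1} and \eqref{Eq:S2} then follow.

By admissibility, $6W=0$, the mappings $\tilde c$ and $\tilde a$ are
alternating, $\tilde a$ is triadditive, and
\begin{equation}\label{Eq:CDefect}
    \tilde c(x+y,z)-\tilde c(x,z)-\tilde c(y,z)=3\tilde a(x,y,z).
\end{equation}
Treating the two primary components of $W$ separately, we can assume that $pW=0$
with $p\in\{2,3\}$. By \eqref{Eq:CDefect}, $\tilde c(py,z)=p\tilde c(y,z)=0$ and
$\tilde c(x+py,z)=\tilde c(x,z)$. So $\tilde c$ and $\tilde a$ are defined on
$V/pV$. Choose an ordered basis $(e_i)$ of $V/pV$, write $x_i$ for the
coordinates of $x+pV$, and set
\begin{displaymath}
    \theta(x,y)=\sum_{i<j}x_iy_j\,\tilde c(e_i,e_j)
        +\sum_{i<j<k}\theta_{ijk}(x,y)\,\tilde a(e_i,e_j,e_k).
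\end{displaymath}
The first sum is biadditive and contributes nothing to $a$, so $a=\tilde a$ by
\eqref{Eq:Minor}. Then \eqref{Eq:Hexagon}, applied to $S$, shows that $c$ also
satisfies \eqref{Eq:CDefect}. Hence the alternating mapping $c-\tilde c$ is
biadditive. It vanishes on pairs of basis vectors, because every $\theta_{ijk}$
does. Thus $c=\tilde c$. In particular, $W$ is generated by the elements
$\tilde c(e_i,e_j)$ and $\tilde a(e_i,e_j,e_k)$ with $i<j<k$ (respectively
$i<j$ for the former), which gives the bound on the dimension.
\end{proof}

\section{Explicit examples}\label{Sc:Explicit}

Let $V=\F_p^d$ with standard basis $e_1,\dots,e_d$. Let $\Lambda^k$ be the $k$th
exterior power of $V$, and let $Z=\Lambda^d\cong\F_p$. Put
\begin{displaymath}
    \theta'(x,y)=\sum_{i<j}x_iy_j\,e_i\wedge e_j,\qquad
    \theta''(x,y)=\sum_{i<j<k}\theta_{ijk}(x,y)\,e_i\wedge e_j\wedge e_k.
\end{displaymath}
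For $\theta'$ we have $c(x,y)=x\wedge y$ and $a=0$. For $\theta''$ we have
$a(x,y,z)=x\wedge y\wedge z$ by \eqref{Eq:Minor}, and $c=0$ when $p=3$. All
loops below are of the form $S[\mu]$, and in each of them $f_d$ is the exterior
product, that is, the determinant.

\subsection{A commutative loop of order $3^{16}$}\label{Ss:Commutative}

Let $p=3$, $d=5$, $W=\Lambda^3$, $\theta=\theta''$, $t_x=0$ and
$r_{x,y}w=w\wedge x\wedge y$. This is a setup with $f_3=0$ and $f_4=0$. The loop
$Q_1=S[\mu]$ is defined on $V\times\Lambda^3\times\Lambda^5$ by
\begin{displaymath}
    (x,u,m)(y,v,n)=\bigl(x+y,\;u+v+\theta''(x,y),\;
        m+n+(u-v)\wedge x\wedge y\bigr).
\end{displaymath}
It is commutative, it has order $3^{5+10+1}$, and it is an AIM loop by Lemma
\ref{Lm:Mu}. With $X_i=(e_i,0,0)$, the associator $[X_1,X_2,X_3]$ has the form
$(0,e_1\wedge e_2\wedge e_3,m)$. By \eqref{Eq:Action} it is moved by
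$L(X_4,X_5)$, so it lies neither in the nucleus nor in the center. Both
assertions of the AIM conjecture therefore fail in $Q_1$.

\subsection{A loop of order $3^{15}$}

Let $p=3$, $d=4$, $W=\Lambda^2\oplus\Lambda^3$ and $\theta=\theta'+\theta''$.
Write $w=w'+w''$ according to this decomposition, and let $t_xw=w''\wedge x$ and
$r_{x,y}w=w'\wedge x\wedge y$. This is a setup with $f_3=0$ and $f_5=0$. The AIM
loop $Q_2=S[\mu]$ has order $3^{4+10+1}$, and its product $(x,u,m)(y,v,n)$ is
\begin{displaymath}
    \bigl(x+y,\;u+v+\theta(x,y),\;m+n+u''\wedge y+(u'-v')\wedge x\wedge y\bigr).
\end{displaymath}

\subsection{A loop of order $2^{15}$}

Let $p=2$ and $d=4$. The mapping $q(x)=\theta'(x,x)$ satisfies
$q(x+y)=q(x)+q(y)+x\wedge y$. Hence
\begin{displaymath}
    f_3(x,y,z)=q(x)\wedge y\wedge z+q(y)\wedge z\wedge x+q(z)\wedge x\wedge y
\end{displaymath}
is alternating and satisfies \eqref{Eq:Admissible}, with $f_4$ the determinant.
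Taking $f_5=0$, we get an admissible triple. Theorem \ref{Th:Realize} yields an
AIM loop $Q_3$ with $f_4\ne0$ whose order divides $2^{4+10+1}$. By Proposition
\ref{Pr:Divisibility} below, the order is exactly $2^{15}$.

\subsection{A loop of order $2^7$}

Let $p=2$, $d=3$, $W=\Lambda^2$, $\theta=\theta'$, $t_xw=w\wedge x$ and $r=0$.
Then $f_4=0$ and $f_5=0$, which is the situation of \cite{DV1}. We obtain a loop
$Q_4$ of Cs\"org\H{o} type and of order $128$, with
\begin{displaymath}
    (x,u,m)(y,v,n)=\bigl(x+y,\;u+v+\theta'(x,y),\;m+n+u\wedge y\bigr).
\end{displaymath}

\section{Orders of loops of Cs\"org\H{o} type}\label{Sc:Orders}

\begin{proposition}\label{Pr:Divisibility}
Let $Q$ be a finite AIM loop.
\begin{enumerate}
\item[(i)] If $f_5\ne0$ then $3^{16}$ divides $|Q|$.
\item[(ii)] If some value of $f_4$ has order divisible by $p\in\{2,3\}$, then
$p^{15}$ divides $|Q|$.
\item[(iii)] If $f_4=0$ and $f_3\ne0$, then $2^7$ divides $|Q|$ and $2^6$ divides
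$|\inn Q|$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the setup attached to $Q$ in the proof of Theorem \ref{Th:Main}, so that
$|Q|=|V||W||Z|$. Let $(n,p)$ be $(5,3)$, $(4,p)$ and $(3,2)$ in the three
respective cases. In each case $f_n$ is additive in every argument, by Theorem
\ref{Th:Forms}. Since $6Z=0$, there are $x_1,\dots,x_n\in Q$ and a homomorphism
$\chi:Z\to\F_p$ such that $\chi f_n(x_1,\dots,x_n)\ne0$. In particular, $p$
divides $|Z|$.

If $k$ homomorphisms from a finite group to $\F_p$ give a nonsingular matrix when
evaluated at $k$ elements, then the group maps onto $\F_p^k$, and $p^k$ divides
its order. On $V$, take the $n$ homomorphisms obtained from
$\chi f_n(x_1,\dots,x_n)$ by letting one argument vary. Their values at
$x_1,\dots,x_n$ form a nonsingular diagonal matrix, so $p^n$ divides $|V|$.

We turn to $W$, using \eqref{Eq:S1} and listing indices in increasing order. In
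case (i), evaluate the ten homomorphisms $\chi r_{x_l,x_m}$ at the ten elements
$a(x_i,x_j,x_k)$. A value is nonzero exactly when the two index sets are
complementary. So $3^{10}$ divides $|W|$.

In case (ii), evaluate the six homomorphisms $\chi r_{x_l,x_m}$ and the four
homomorphisms $\chi t_{x_l}$ at the six elements $c(x_i,x_j)$ and the four
elements $a(x_i,x_j,x_k)$. In the block of $r$ against $c$, and in the block of
$t$ against $a$, an entry is nonzero exactly when the index sets are
complementary. The block of $r$ against $a$ is zero, because $f_5$ is evaluated
there with a repeated argument. So the matrix is nonsingular, and $p^{10}$
divides $|W|$.

In case (iii), the three homomorphisms $\chi t_{x_k}$ and the three elements
$c(x_i,x_j)$ show in the same way that $2^3$ divides $|W|$. This proves all
claims about $|Q|$.

Finally, let $H=\inn Q$ in case (iii). By \eqref{Eq:Commute}, the mapping
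$h\mapsto(\chi d_h([x_i,x_j]))_{i<j}$ is a homomorphism $H\to\F_2^3$. The images
of the $T(x_k)$ show that it is onto. By Lemma \ref{Lm:Hom}, its kernel contains
$H_0=H\cap M(Z)$. Similarly, $h\mapsto(\chi d_h(x_k))_k$ is a homomorphism
$H_0\to\F_2^3$. It is onto, because $T([x_i,x_j])\in H_0$ and
$[x_k,[x_i,x_j]]=-f_3(x_i,x_j,x_k)$. Hence $2^6$ divides $|H|$.
\end{proof}

\begin{theorem}\label{Th:Orders}
Let $n$ be a positive integer.
\begin{enumerate}
\item[(i)] There is a loop of Cs\"org\H{o} type of order $n$ if and only if
$2^7$ or $3^{15}$ divides $n$.
\item[(ii)] There is a counterexample to the AIM conjecture of order $n$ if and
only if $2^{15}$ or $3^{15}$ divides $n$.
\item[(iii)] There is a commutative loop of Cs\"org\H{o} type of order $n$ if
and only if $3^{16}$ divides $n$.
\end{enumerate}
Moreover, $|\mlt Q|\ge8192$ for every loop $Q$ of Cs\"org\H{o} type.
\end{theorem}
\begin{proof}
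In a loop of Cs\"org\H{o} type, one of the three forms is nonzero. In a
counterexample to the conjecture, $f_4$ or $f_5$ is nonzero, by Corollary
\ref{Cr:Conjecture}. In a commutative loop, $f_3$ and $f_4$ vanish. Since
$6f_4=0$, the divisibility conditions are necessary by Proposition
\ref{Pr:Divisibility}. For sufficiency, take direct products of cyclic groups
with $Q_4$ or $Q_2$ in (i), with $Q_3$ or $Q_2$ in (ii), and with $Q_1$ in
(iii).

For the last claim we can assume that $Q$ is finite. If $f_4$ or $f_5$ is
nonzero then $|\mlt Q|\ge|Q|\ge2^{15}$. Otherwise
$|\mlt Q|=|Q|\cdot|\inn Q|\ge2^7\cdot2^6$.
\end{proof}

The multiplication group of Cs\"org\H{o}'s loop has order $8192$ \cite{Csorgo}.
Her example is therefore as small as possible, both in its order and in the
order of its multiplication group.

\section{Open problems}

Theorem \ref{Th:Main} does not say when two modifications are isomorphic, and
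the proof of Proposition \ref{Pr:Abelian} depends on $\inn Q$ being abelian. This
suggests the following questions.

\begin{problem}
\begin{enumerate}
\item[(i)] How many loops of Cs\"org\H{o} type of order $128$ are there, up to
isomorphism?
\item[(ii)] Which finite abelian groups are inner mapping groups of loops of
Cs\"org\H{o} type?
\item[(iii)] If $\inn Q$ is nilpotent of class $k\ge2$, must $Q$ be nilpotent of
class bounded in terms of $k$?
\end{enumerate}
\end{problem}

\end{document}
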